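\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{alphathm}{Theorem}
\renewcommand{\thealphathm}{\Alph{alphathm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\psl}{{\rm PSL}(2,\mathbb{R})}

\begin{document}

\title{Hitchin representations, entropy, and proper affine actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hitchin representations $\rho:\pi_1(\Sigma)\to G$ of a closed surface group into an arbitrary adjoint split real semisimple Lie group, by cutting the surface along a maximal geodesic lamination and regluing triangles of flags.

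We prove that ${\rm Ad}\circ\rho$ is the linear part of a properly discontinuous affine action on the Lie algebra of $G$ if and only if $\rho$ is not Fuchsian. We also prove that the critical exponent in the symmetric space of $G$ has no critical point outside the Fuchsian locus. For quasi-Fuchsian representations, the corresponding statements were obtained by Bridgeman, Canary, and Sambarino near the Fuchsian locus. Here they hold on the whole component.

Both results come from the existence, at every non-Fuchsian point, of an infinitesimal deformation that lengthens all closed curves at a uniform rate. To find it, we extend the convexity of length functions in shear coordinates to all simply laced groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be the fundamental group of a closed oriented surface $\Sigma$ of genus at least two. Let $\g$ be a split real semisimple Lie algebra, and let $G={\rm Aut}(\g)^\circ$ be its adjoint group. A representation $\Gamma\to G$ is \emph{Fuchsian} if it is the holonomy of a hyperbolic structure followed by a principal embedding $\psl\to G$. The continuous deformations of such representations were singled out by Hitchin \cite{Hit92} and now bear his name. By work of Labourie \cite{La06} and of Fock and Goncharov \cite{FG06}, they are discrete and faithful, and they have positive boundary maps and well behaved length spectra.

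Much less is known about how the length spectrum as a whole moves with the representation. We consider two problems of this kind. The first comes from affine geometry. A tangent vector at $\rho$ is given by a cocycle $\zeta:\Gamma\to\g$, and hence by an affine action
\begin{equation}\label{eq:affine}
\gamma\cdot y=\rho(\gamma)y+\zeta(\gamma)
\end{equation}
on $\g$. For which $\rho$ can this action be properly discontinuous? The second concerns entropy. For ${\rm PSL}(n,\R)$, it is maximal exactly at Fuchsian representations, by Crampon \cite{Cr09} and by Potrie and Sambarino \cite{PS17}. Does it have other critical points? Bridgeman, Canary, and Sambarino \cite{BCS26} recently studied both problems on quasi-Fuchsian space, and solved them on explicit neighborhoods of the Fuchsian locus.

In this article we solve the first problem on every Hitchin component, and the second one for the entropy of the symmetric space. The strategy comes from Mazzoli and Viaggi \cite{MV22}. They cut a maximal representation in ${\rm SO}_0(2,n+1)$ along a maximal lamination, record the relative positions of the plaques by shears, and reglue the plaques into a hyperbolic surface with shorter closed curves. Convexity of length functions on Teichm\"uller space then makes the inequality uniform. We apply this cutting and regluing to triangles of flags, and we too conclude by an argument in Teichm\"uller space.

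Let us introduce the lengths involved. Denote by $J_\rho(\gamma)\in\fa$ the Jordan projection of $\rho(\gamma)$, and by $h\in\fa$ the vector on which all simple roots take the value $2$. Fix an invariant form $\langle\bullet,\bullet\rangle$ on $\g$ which is a positive multiple of the Killing form on each simple factor. We consider:
\begin{itemize}
\item The \emph{Riemannian length} $D_\rho(\gamma):=2\|J_\rho(\gamma)\|/\|h\|$, which is the translation length of $\rho(\gamma)$ in the symmetric space of $G$.
\item The \emph{principal length} $L_\rho(\gamma):=2\langle J_\rho(\gamma),h\rangle/\|h\|^2$.
\end{itemize}
We have $L_\rho\le D_\rho$, and for a Fuchsian representation both equal the hyperbolic length. We write $|\gamma|$ for the length of $\gamma$ in a reference hyperbolic metric.

Our results can be summarized as follows:
\begin{enumerate}[(a)]
\item A Hitchin representation has a proper affine deformation on $\g$ if and only if it is not Fuchsian (Theorem \ref{thm:affine}).
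\item The entropies of $D_\rho$ and $L_\rho$ have no critical point outside the Fuchsian locus (Theorem \ref{thm:entropy}).
\item Every non-Fuchsian Hitchin representation admits a uniformly lengthening deformation (Theorem \ref{thm:lengthening}).
\item For simply laced $G$, all Hitchin representations arise by gluing triangles of flags, and lengths are convex in the gluing parameters (Theorem \ref{thm:convex}).
\end{enumerate}
We discuss these points in turn.

\subsection{Proper affine actions}
Margulis \cite{Ma83} discovered proper affine actions of free groups on $\mathfrak{sl}(2,\R)$, and Smilga \cite{Sm16} extended the construction to all non-compact semisimple Lie algebras. Closed surface groups behave differently. Their linear part cannot be Fuchsian in ${\rm SO}_0(2,1)$, by Mess \cite{Me07}, or in any irreducible representation of $\psl$, by Labourie \cite{La01}. Danciger and Zhang \cite{DZ19} ruled out all Hitchin representations in ${\rm SL}(n,\R)$ acting on $\R^n$. Proper actions of surface groups were first found by Danciger, Gu\'eritaud, and Kassel \cite{DGK20}, by means of Coxeter groups.

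In the adjoint representation, the Fuchsian obstruction turns out to be the only one:

\begin{alphathm}\label{thm:affine}
Let $\rho:\Gamma\to G$ be a Hitchin representation. There exists a cocycle $\zeta$ for which the action \eqref{eq:affine} is properly discontinuous if and only if $\rho$ is not Fuchsian.
\end{alphathm}

For instance, every non-hyperbolic convex projective structure on $\Sigma$ gives rise to a complete flat affine $8$-manifold with fundamental group $\Gamma$.

The main content of Theorem \ref{thm:affine} is existence. The Fuchsian case uses the method of Goldman, Labourie, and Margulis \cite{GLM09}, and closely related non-properness statements are due to Ghosh \cite{Gh23} and Sambarino \cite{Sa24}. We prove it for completeness.

\subsection{Critical points of entropy}
For $E\in\{D,L\}$, set
\[
\delta_E(\rho):=\limsup_{R\to\infty}\frac1R\log\#\{[\gamma]\mid E_\rho(\gamma)\le R\},
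\]
where $[\gamma]$ runs over conjugacy classes. The number $\delta_D(\rho)$ is the critical exponent of $\rho(\Gamma)$ in the symmetric space. Its quasi-Fuchsian analogue is the Hausdorff dimension of the limit set, whose critical points were studied in \cite{Br10,BCS26}.

\begin{alphathm}\label{thm:entropy}
Let $\rho$ be a non-Fuchsian Hitchin representation. There exist a real analytic path $(\rho_t)$ with $\rho_0=\rho$ and a constant $c>0$ such that
\[
\delta_E(\rho_t)\le\delta_E(\rho)-ct,\qquad \delta_E(\rho_{-t})\ge\delta_E(\rho)+ct
\]
for $E\in\{D,L\}$ and all small $t>0$. In particular, $\rho$ is not a critical point of either entropy.
\end{alphathm}

For ${\rm PSL}(3,\R)$, the principal length is the Hilbert length, so the theorem covers the topological entropy of convex projective surfaces. We do not settle the question for the Hilbert entropy in ${\rm PSL}(n,\R)$ with $n\ge4$, or for the spectral radius entropy with $n\ge3$.

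\subsection{Lengthening deformations}
Denote by $\dot L_\zeta(\gamma)$ and $\dot D_\zeta(\gamma)$ the derivatives of the two lengths in the direction $\zeta$. Theorems \ref{thm:affine} and \ref{thm:entropy} follow from:

\begin{alphathm}\label{thm:lengthening}
Every non-Fuchsian Hitchin representation admits a cocycle $\zeta$ such that $\dot L_\zeta(\gamma)\ge|\gamma|$ and $\dot D_\zeta(\gamma)\ge|\gamma|$ for all $\gamma\in\Gamma-\{1\}$.
\end{alphathm}

Here is the idea, for the principal length. By duality, if no such cocycle exists, then $\rho$ is a critical point of the length of some geodesic current $\mu$. Convexity makes $\rho$ a minimum. On the other hand, $h$ belongs to the principal $\mathfrak{sl}_2$, so the principal length does not vary to first order in the directions normal to the Fuchsian locus (compare with the variation formulas of Labourie and Wentworth \cite{LW18}). A hyperbolic metric minimizing the length of $\mu$ is therefore a second minimum. We show that such a metric exists, and that the two minima have the same length spectrum.

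\subsection{Triangles of flags and convexity}
A linear form on $\fa$ is \emph{dominant} if it is a non-negative combination of fundamental weights. The convexity used above is the following:

\begin{alphathm}\label{thm:convex}
Suppose that $\g$ is simply laced. There exist an open convex subset $\cP$ of a finite dimensional affine space and a real analytic family $(\rho_\sigma)_{\sigma\in\cP}$ of Hitchin representations such that:
\begin{enumerate}[(i)]
\item Every Hitchin representation is conjugate to some $\rho_\sigma$.
\item The function $\sigma\mapsto\chi(J_{\rho_\sigma}(\gamma))$ is convex for every $\gamma\in\Gamma$ and every dominant $\chi$.
\item If $\sigma$ tends to a point of $\partial\cP$, then $J_{\rho_\sigma}(\gamma)$ tends to a wall of the Weyl chamber for some $\gamma\ne1$.
\end{enumerate}
\end{alphathm}

For $\psl$, convexity in shear coordinates is due to Bestvina, Bromberg, Fujiwara, and Souto \cite{BBFS13}. The closest earlier result is that of Gupta \cite{Gu26}. Building on work with Barman \cite{BG26}, he proved convexity for ${\rm PSL}(n,\R)$ in the coordinates of Bonahon and Dreyer \cite{BD17}, and used it to extend a domination theorem of Tholozan \cite{Th17}.

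Like Gupta, we pass from positivity of matrix entries to convexity by the argument of Kingman \cite{Ki61}. Planar networks are replaced here by Lusztig's canonical bases. For punctured surfaces, positivity statements of this kind are due to Fock and Goncharov \cite{FG06} and to Ishibashi and Oya \cite{IO23}. The groups that are not simply laced will be reached by folding.

\subsection{The anti-de Sitter case}
When $G=\psl\times\psl$, a Hitchin representation is a pair of hyperbolic surfaces $(X,Y)$, or a globally hyperbolic anti-de Sitter $3$-manifold \cite{Me07}. It is Fuchsian when $X=Y$. The cross ratio used in \cite{MV22} is then the geometric mean of those of $X$ and $Y$, so the pleated surface is their midpoint in shear coordinates. Thus Theorem \ref{thm:convex} generalizes the domination theorem of \cite{MV22} for this group. Theorems \ref{thm:affine} and \ref{thm:entropy} give global Lorentzian counterparts of the results of \cite{BCS26}.

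\subsection*{Outline}
Section \ref{sec:prelim} collects the background on split groups, Hitchin representations, and geodesic currents. In Section \ref{sec:gluing} we glue triangles of flags and prove Theorem \ref{thm:convex}. In Section \ref{sec:minima} we locate the minima of length functions (Proposition \ref{pro:minima}) and deduce Theorem \ref{thm:lengthening}. Section \ref{sec:applications} contains the proofs of Theorems \ref{thm:affine} and \ref{thm:entropy}.

\section{Preliminaries}\label{sec:prelim}

Here we fix notation and state the results that we borrow. We begin with Lie theory and total positivity, continue with Hitchin representations, and end with the lengths of geodesic currents.

\subsection{Split groups}
Choose Chevalley generators $e_i,f_i,h_i$ of $\g$. They determine a decomposition $\g=\fn^-\oplus\fa\oplus\fn^+$, subgroups $U^\pm=\exp\fn^\pm$ and $A=\exp\fa$, an open Weyl chamber $\fa^+$, and two transverse full flags $F^\pm$. The stabilizer of $F^\pm$ is $MAU^\pm$, where $M$ is finite. The group $U^\pm$ acts simply transitively on the flags transverse to $F^\pm$. A \emph{frame} for a pair of transverse flags is an element of $G$ sending $(F^+,F^-)$ to that pair.

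Write $h=\sum r_ih_i$, where all $r_i$ are positive. The vectors $e=\sum\sqrt{r_i}\,e_i$, $h$, and $f=\sum\sqrt{r_i}\,f_i$ define a principal embedding $\iota:\psl\to G$. All other principal embeddings are conjugate to $\iota$ under ${\rm Aut}(\g)$. Set
\[
w:=\iota\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad g^\dagger:=wg^{-1}w.
\]
Then $w^2=1$ and $w(e_i)=-f_{i^*}$, where $i\mapsto i^*$ is the opposition involution. Hence $\dagger$ is an involutive anti-automorphism that exchanges $\exp(te_i)$ with $\exp(tf_{i^*})$ and preserves $\exp\fa^+$. We denote by $\theta$ the automorphism exchanging $e_i$ and $f_i$. Both $\dagger$ and $\theta$ extend to the enveloping algebra.

\subsection{Total positivity and canonical bases}
Given a reduced word $(i_1,\dots,i_m)$ for the longest element of the Weyl group, set
\begin{equation}\label{eq:u}
u(t):=\exp(t_1e_{i_1})\cdots\exp(t_me_{i_m}).
\end{equation}
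By the Bruhat decomposition, $u(t)F^-$ is transverse to $F^-$ whenever all $t_k$ are non-zero. This also holds for complex $t_k$, in the complex flag manifold. The set $U^+_{>0}:=u(\R_{>0}^m)$ does not depend on the word, is normalized by $A$, and contains $\exp(e)$ (see \cite{Lu94}).

\begin{thm}[Lusztig {\cite[\S14.4 and Proposition 21.1.2]{Lu93}}]\label{thm:lusztig}
Suppose that $\g$ is simply laced. The enveloping algebra of $\fn^-$ has a basis $\B^-$ of weight vectors, containing the $f_i$, with the following properties:
\begin{enumerate}
\item Its structure constants are non-negative.
\item It is preserved by diagram automorphisms and by the anti-automorphism fixing all $f_i$.
\item If $V$ is an irreducible module with highest weight vector $\eta$, then the non-zero vectors $b\eta$, for $b\in\B^-$, are distinct and form a basis of $V$, called the \emph{canonical basis}. For fixed $b$, we have $b\eta\neq0$ if the highest weight is far enough from the walls.
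\item The canonical basis of $V$ is also a canonical basis of the module obtained by twisting $V$ by $\theta$.
\end{enumerate}
\end{thm}

Set $\B^+:=\theta(\B^-)$. By (1), (3), and (4), all elements of $\B^+\cup\B^-$ act by non-negative matrices in canonical bases. By (2), $\dagger$ exchanges $\B^+$ and $\B^-$.

\subsection{Hitchin representations}
Let $\T$ be the Teichm\"uller space of $\Sigma$, and let $j_X$ be a holonomy of $X\in\T$. The reference metric identifies $\widetilde\Sigma$ with the upper half-plane and $\partial\Gamma$ with $\R\cup\{\infty\}$.

\begin{dfn}[Hitchin Representation]
A representation is \emph{Hitchin} if it lies in the connected component of ${\rm Hom}(\Gamma,G)$ containing the representations $\iota\circ j_X$.
\end{dfn}

\begin{thm}[{\cite{La06,FG06}, see also \cite{GW12,GLW21}}]\label{thm:hitchin}
A Hitchin representation $\rho$ is Borel Anosov and acts semisimply on $\g$. Its boundary map $\xi$ is continuous and equivariant, sends distinct points to transverse flags, and satisfies:
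\begin{enumerate}
\item For $\gamma\ne1$ we have $J_\rho(\gamma)\in\fa^+$ and $\rho(\gamma)=\phi\exp(J_\rho(\gamma))\phi^{-1}$, where $\phi$ is any frame for $(\xi(\gamma^+),\xi(\gamma^-))$.
\item If $(p,q,r)$ has the cyclic order of $(\infty,0,1)$, then
\[
(\xi(p),\xi(q),\xi(r))=\phi\cdot(F^+,F^-,uF^-)
\]
for some $\phi\in G$ and $u\in U^+_{>0}$. The coset $\phi A$ is unique.
\end{enumerate}
\end{thm}

In particular $\rho$ has trivial centralizer, so it is a smooth point of ${\rm Hom}(\Gamma,G)$ by \cite{Go84}. Every cocycle is therefore of the form $\zeta(\gamma)=\frac{d}{dt}|_{t=0}\,\rho_t(\gamma)\rho(\gamma)^{-1}$ for a real analytic path $(\rho_t)$. Differentiating (1), we see that the derivative of $J_{\rho_t}(\gamma)$ is the $\fa$-component of $\phi^{-1}\zeta(\gamma)$. Thus
\begin{equation}\label{eq:variation}
\dot L_\zeta(\gamma)=\frac{2\langle\zeta(\gamma),\phi h\rangle}{\|h\|^2},\qquad
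\dot D_\zeta(\gamma)=\frac{2\langle\zeta(\gamma),\phi J_\rho(\gamma)\rangle}{\|h\|\,\|J_\rho(\gamma)\|}.
\end{equation}

We also need two facts about Jordan spectra. The first is the properness of the spectrum on the character variety (Parreau \cite{Pa12}). Since a connected component is closed, it gives:

\begin{thm}\label{thm:proper}
Let $(\rho_n)$ be Hitchin representations such that $J_{\rho_n}(\gamma)$ is bounded for each $\gamma$. Then, up to conjugation and extraction, $\rho_n$ converges to a Hitchin representation.
\end{thm}

\begin{lem}\label{lem:fuchsian}
A Hitchin representation $\rho$ is Fuchsian if and only if $J_\rho=\frac12L_X\,h$ for some $X\in\T$, where $L_X$ is the length spectrum of $X$.
\end{lem}

\begin{proof}
One direction is clear. If $J_\rho=\frac12L_Xh$, then $\rho$ and $\iota\circ j_X$ are semisimple and have the same character on $\g$, by Theorem \ref{thm:hitchin}. So $\rho=\iota'\circ j_X$, where $\iota'$ is conjugate to $\iota$ in ${\rm GL}(\g)$. As $j_X(\Gamma)$ is Zariski dense, $\iota'$ takes values in ${\rm Aut}(\g)$, and hence in $G$. It splits $\g$ into ${\rm rank}(\g)$ irreducible summands, a property that characterizes principal embeddings.
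\end{proof}

\subsection{Geodesic currents}
By a \emph{current} we mean a finite measure $\mu$ on $T^1\Sigma$ that is invariant under the reference geodesic flow. We denote by $|\mu|$ its mass and by $\cC$ the cone of currents. Weighted closed orbits are dense in $\cC$, and the currents of mass one form a compact set.

Forgetting orientations, we obtain Bonahon's continuous intersection form $i(\bullet,\bullet)$ and the lengths $L_X(\mu)$ (see \cite{Bo88}). A current $\mu$ \emph{fills} if $i(\mu,\nu)>0$ for all $\nu\ne0$.

\begin{lem}\label{lem:fills}
If $\mu\neq0$ and $X\mapsto L_X(\mu)$ attains its minimum on $\T$, then $\mu$ fills.
\end{lem}

\begin{proof}
If $\mu$ does not fill, then $i(\mu,\nu)=0$ for some non-zero measured lamination $\nu$ (see \cite{BIPP21}). An earthquake along $\nu$ changes the length of a closed curve $\gamma$ by at most $i(\gamma,\nu)$ \cite{Ke83}. By continuity it preserves the length of $\mu$, so there are two distinct minima. This contradicts the strict convexity of the length of a current along Weil--Petersson geodesics (Wolpert \cite[\S3]{Wo06}).
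\end{proof}

For a Hitchin representation $\rho$, the vectors $J_\rho(\gamma)$ are the periods of a H\"older function $T^1\Sigma\to\fa$ (see \cite{Sa14,PS17}). Hence $J_\rho$ extends to a continuous linear map on $\cC$, which sends $\cC-\{0\}$ into $\fa^+$ by the Anosov property. We define $L_\rho(\mu)$ and $D_\rho(\mu)$ by the formulas of the introduction.

The form $\langle\bullet,h\rangle$ is invariant under the opposition involution, and it is a combination of all fundamental weights with positive coefficients. The cross ratios of these weights are positive, by Martone and Zhang \cite{MZ19} for ${\rm PSL}(n,\R)$, and by Beyrer, Guichard, Labourie, Pozzetti, and Wienhard \cite{BGLPW} in general. Positive cross ratios have Liouville currents \cite{MZ19}, and so:

\begin{thm}\label{thm:liouville}
For every Hitchin representation $\rho$ there is a current $\nu_\rho$ such that $L_\rho(\bullet)=i(\nu_\rho,\bullet)$.
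\end{thm}

Finally, we record the regularity of lengths in families (compare with \cite{BCLS15}).

\begin{lem}\label{lem:analytic}
Let $(\rho_\sigma)$ be a real analytic family of Hitchin representations. For each $\mu\in\cC$, the map $\sigma\mapsto J_{\rho_\sigma}(\mu)$ is real analytic. This map and all its derivatives in $\sigma$ are jointly continuous in $(\sigma,\mu)$.
\end{lem}

\begin{proof}
Near a given parameter, extend the family holomorphically to a complex ball, with values in the complexified group. The Anosov property is open \cite{GW12}, so we may assume that all these representations are Borel Anosov.

Let $V$ be an irreducible representation of $G$ with highest weight $\chi\ne0$, and let $\gamma\neq1$. Throughout the ball, $\rho_\sigma(\gamma)$ has a simple eigenvalue of largest modulus on $V$. Its logarithm is a holomorphic extension of $\chi(J_{\rho_\sigma}(\gamma))$. After shrinking the ball, its real part lies in $[0,C|\gamma|]$, with $C$ independent of $\gamma$, by submultiplicativity of norms. Divided by $|\gamma|$, these extensions thus form a normal family. The statement follows from the density of weighted closed orbits and Vitali's theorem.
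\end{proof}

\section{Gluing triangles of flags}\label{sec:gluing}

Throughout this section $\g$ is simply laced, and our goal is Theorem \ref{thm:convex}. As in the construction of photon structures in \cite[\S8]{MV22}, we assemble triangles into pairs of pants, and pairs of pants into a closed surface.
\begin{description}
\item[\S\ref{sub:triangles}] We show that all six ways of crossing a triangle are given by matrices with log-convex entries.
\item[\S\ref{sub:closed}] We glue the triangles and define the family $(\rho_\sigma)$.
\item[\S\ref{sub:onto}] We check that it contains every Hitchin representation up to conjugation.
\item[\S\ref{sub:convex}] We deduce the convexity of lengths.
\end{description}

\subsection{Triangles of flags}\label{sub:triangles}
A non-negative function $k$ on a convex set is \emph{log-convex} if $k((1-s)x+sy)\le k(x)^{1-s}k(y)^s$ for $0<s<1$. The property is stable under products, pointwise limits and, by H\"older's inequality, sums.

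\begin{dfn}[Admissible Map]
A map $g$ from a convex set to $G$ is \emph{admissible} if the matrix entries of $g$ and of $g^\dagger$ are log-convex in the canonical basis of every irreducible representation of $G$.
\end{dfn}

Admissible maps are stable under products, pointwise limits, and $\dagger$. A map into $A$ whose logarithm is affine is admissible.

For $\tau\in\R^m$, let $u=u(t)$ be given by \eqref{eq:u} with $t_k=e^{\tau_k}$. Since $uwF^+=uF^-$ is transverse to $F^-$, we can write in a unique way
\begin{equation}\label{eq:gauss}
uw=v\,a\,z^{-1},\qquad v\in U^-,\quad a\in MA,\quad z\in U^+.
\end{equation}
For $u=\exp(e)$, a computation in $\psl$ gives $a=1$. By connectedness, $a\in A$ for all $\tau$.

\begin{lem}\label{lem:triangle}
As functions of $\tau$, the maps $u,v,z$ are admissible and $\log a$ is affine.
\end{lem}

\begin{proof}
The map $u$ is admissible because $e_i$ and $f_i$ act by non-negative matrices.

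Let $V$ be irreducible with highest weight $\chi$. Let $\eta,\eta'$ be the highest and lowest vectors of its canonical basis, so that $w\eta=\kappa\eta'$ for a constant $\kappa$. The coordinates of $u(t)\eta'$ are polynomials in $t$ with non-negative coefficients. Call $P(t)$ the coordinate along $\eta$. By transversality, $P$ has no zero on $(\C^*)^m$, so it is a monomial. Applying \eqref{eq:gauss} to $\eta$, we find
\[
e^{\chi(\log a)}=\kappa P(t),\qquad v\eta=\frac{u(t)\eta'}{P(t)}.
\]
The first identity shows that $\log a$ is affine in $\tau$.

Now expand $v=\sum_{b\in\B^-}c_b(\tau)\,b$ in the completed enveloping algebra of $\fn^-$. Given $b$, choose $V$ with $b\eta\ne0$. Then $c_b$ is a coordinate of $v\eta$. By the second identity it is a Laurent polynomial in $t$ with non-negative coefficients, hence a log-convex function of $\tau$. The elements $b$ and $b^\dagger$ act by non-negative matrices, and only finitely many of them are non-zero on a given representation. Therefore $v$ is admissible. For the same reason $\theta(v)=\sum c_b\,\theta(b)$ is admissible.

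Finally, \eqref{eq:gauss} gives $zF^-=wu^{-1}F^-=u^\dagger F^+$, and so
\[
\theta(z)F^+=\theta(u^\dagger)F^-,\qquad \theta(u^\dagger)=\exp(t_me_{i_m^*})\cdots\exp(t_1e_{i_1^*}).
\]
Thus $\theta(z)$ is the element $v$ associated to the reduced word $(i_m^*,\dots,i_1^*)$. By the previous paragraph, $z$ is admissible.
\end{proof}

Orient the sides of an ideal triangle clockwise, so that the triangle lies on their right, and call them $\ell^1,\ell^2,\ell^3$ in cyclic order. Place $F^+$ and $F^-$ at the head and tail of $\ell^1$, and $uF^-$ at the third vertex. Then
\[
\phi^1:=1,\qquad\phi^2:=uw,\qquad\phi^3:=vw
\]
are frames for the flags at the heads and tails of the three sides. Define the \emph{transitions} $T_{jk}:=(\phi^j)^{-1}\phi^kw$ for $j\ne k$. We have $T_{kj}=T_{jk}^\dagger$ and
\begin{equation}\label{eq:transitions}
T_{12}=u,\qquad T_{23}=za^{-1},\qquad T_{31}=v^\dagger.
\end{equation}
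By Lemma \ref{lem:triangle}, all six transitions are admissible. The three in \eqref{eq:transitions} lie in $U^+A$, and their $A$-components have affine logarithms.

\subsection{Pairs of pants and closed surfaces}\label{sub:closed}
Choose a pants decomposition of $\Sigma$, and cut each pair of pants into two ideal triangles with one spike spiraling to each boundary curve. Let $\lambda$ be the lift to $\widetilde\Sigma$ of the resulting maximal lamination. A leaf of $\lambda$ is \emph{closed} if it covers a pants curve, and \emph{isolated} otherwise. All leaves are oriented, and a bar denotes reversal.

We choose the directions of spiraling so that, for every closed leaf $c$, the leaves accumulating on $c$ from the right share its head. Oriented towards that point, they form the \emph{fan} $(\ell_k)_{k\in\mathbb Z}$ of $c$. We index it so that $\ell_{k+1}$ is on the right of $\ell_k$. Then $\ell_k\to c$ as $k\to-\infty$. If $\gamma_c$ generates the stabilizer of $c$ and translates towards its head, then $\gamma_c\ell_k=\ell_{k+2}$.

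Choose a representative in each $\Gamma$-orbit of plaques, and number its sides. Choose an oriented representative in each orbit of unoriented leaves. For each closed representative $c$, fix indexings $(\ell_k)$ and $(\ell_k')$ of the fans of $c$ and $\bar c$.

\begin{dfn}[Gluing Parameter]
A \emph{gluing parameter} $\sigma$ consists of a vector $\tau\in\R^m$ for each representative plaque, and of a \emph{shear} $\log s_\ell\in\fa$ for each representative leaf $\ell$, closed or isolated.
\end{dfn}

We look for a map $\phi$ from oriented isolated leaves to $G$. Given such a map, set
\[
R(\ell',\ell):=w\,\phi(\ell')^{-1}\phi(\ell),\qquad\text{so that}\qquad R(\ell,\ell')=R(\ell',\ell)^\dagger.
\]
We first impose two rules, on the representatives and on all their $\Gamma$-translates:
\begin{enumerate}[(G1)]
\item For a plaque with sides $\ell^1,\ell^2,\ell^3$, we have $\phi(\ell^j)=\phi(\ell^1)\phi^j$.
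\item For an isolated leaf $\ell$, we have $R(\bar\ell,\ell)=s_\ell$.
\end{enumerate}
The plaques in a lift of a pair of pants are arranged in a tree. Hence, on each such lift, the rules have a solution, unique up to left multiplication by $G$. They give
\begin{equation}\label{eq:crossplaque}
\phi(\ell^j)^{-1}\phi(\bar\ell^k)=T_{jk}\,R(\ell^k,\bar\ell^k),
\end{equation}
which is an admissible function of $\sigma$.

For a closed representative $c$, let $b_c:=\phi(\ell_0)^{-1}\phi(\ell_2)$. It is a product of two factors \eqref{eq:crossplaque} whose transitions are among those in \eqref{eq:transitions}. So $b_c$ is admissible and lies in $U^+A$, and its $A$-component $a_c$ has affine logarithm. Define $b_{\bar c}$ and $a_{\bar c}$ in the same way from $(\ell'_k)$, and set
\[
\cP:=\{\sigma\mid a_{\bar c}^\dagger=a_c\text{ and }\log a_c\in\fa^+\text{ for all closed representatives }c\}.
\]
This is an open convex subset of the affine space defined by the equalities.

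For $\sigma\in\cP$, conjugation by $a_c^{-1}$ contracts $U^+$. Hence $b_c=n_c^{-1}a_cn_c$ for a unique $n_c\in U^+$, which depends analytically on $\sigma$. Moreover
\[
n_c=\lim_{k\to\infty}a_c^{-k}b_c^k,
\]
so $n_c$ is admissible on $\cP$. The same holds for $n_{\bar c}$. Our last rule, again imposed on all $\Gamma$-translates, is:
\begin{enumerate}[(G3)]
\item For a closed representative $c$, we have $R(\ell_0',\ell_0)=n_{\bar c}^\dagger\,s_c\,n_c$.
\end{enumerate}

\begin{pro}\label{pro:gluing}
For $\sigma\in\cP$, the three rules have a solution $\phi$, unique up to left multiplication. There is a representation $\rho_\sigma$ such that $\phi(\gamma\ell)=\rho_\sigma(\gamma)\phi(\ell)$ for all $\gamma$ and $\ell$.
\end{pro}

\begin{proof}
The equation in (G3) determines the solution on one side of $c$ from the solution on the other side. It implies, for all integers $p,q$, that
\begin{equation}\label{eq:crossclosed}
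R(\ell'_{2q},\ell_{2p})=(b_{\bar c}^\dagger)^q\,R(\ell_0',\ell_0)\,b_c^p=n_{\bar c}^\dagger\,a_c^{p+q}s_c\,n_c.
\end{equation}
The element $\gamma_c^p$ sends $(\ell_0',\ell_0)$ to $(\ell'_{-2p},\ell_{2p})$, so all translates of (G3) along $c$ are equivalent. The lifts of the pairs of pants are arranged in a tree, and existence and uniqueness follow. If $\phi$ is a solution, then so is $\ell\mapsto\phi(\gamma\ell)$, and uniqueness provides $\rho_\sigma(\gamma)$.
\end{proof}

We normalize $\phi$ to equal $1$ on a fixed leaf. Then $\rho_\sigma$ is real analytic in $\sigma$. Since $\rho_\sigma(\gamma_c)$ is conjugate to $b_c$, we have
\begin{equation}\label{eq:cuff}
J_{\rho_\sigma}(\gamma_c)=\log a_c.
\end{equation}

\subsection{Cutting a Hitchin representation}\label{sub:onto}

\begin{pro}\label{pro:onto}
Every Hitchin representation is conjugate to some $\rho_\sigma$ with $\sigma\in\cP$, and every such $\rho_\sigma$ is Hitchin.
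\end{pro}

\begin{proof}
Let $\rho$ be Hitchin. Apply Theorem \ref{thm:hitchin}(2) to each representative plaque. We obtain a frame $\phi(\ell^1)$ and an element of $U^+_{>0}$, hence a vector $\tau$. Extend $\phi$ by (G1) and by $\rho$-equivariance. Then $\phi(\ell)$ is a frame for the flags at the head and tail of $\ell$, for every isolated leaf. Thus (G2) defines elements $s_\ell\in MA$.

The pairs consisting of a Hitchin representation and a choice of the frames $\phi(\ell^1)$ form a connected space, because each frame ranges over a coset of $A$. The $M$-component of $s_\ell$ is continuous on this space, hence constant. For $\rho=\iota\circ j_X$, we can take $u=\exp(e)$ and work inside $\iota(\psl)$, which meets $MA$ in a subgroup of $A$. So $s_\ell\in A$ for every $\rho$.

Let $c$ be a closed representative. The element $b_c=\phi(\ell_0)^{-1}\rho(\gamma_c)\phi(\ell_0)$ has attracting flag $F^+$, so $\log a_c=J_\rho(\gamma_c)\in\fa^+$. Likewise $\log a_{\bar c}=J_\rho(\gamma_c^{-1})$, which gives $a_{\bar c}^\dagger=a_c$.

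The element $\phi(\ell_0)n_c^{-1}$ conjugates $a_c$ to $\rho(\gamma_c)$, so it is a frame for the flags at the head and tail of $c$. In the same way, $\phi(\ell_0')n_{\bar c}^{-1}$ is a frame for $\bar c$. Solving (G3) for the shear, we get
\[
s_c=w\,\big(\phi(\ell_0')n_{\bar c}^{-1}\big)^{-1}\big(\phi(\ell_0)n_c^{-1}\big)\in MA.
\]
The connectedness argument again shows that $s_c\in A$. We have found $\sigma\in\cP$ for which $\phi$ solves the three rules, so $\rho$ is conjugate to $\rho_\sigma$.

The second assertion holds because $\cP$ is connected.
\end{proof}

\subsection{The proof of Theorem \ref{thm:convex}}\label{sub:convex}

\begin{proof}
Property (i) is Proposition \ref{pro:onto}, and property (iii) follows from \eqref{eq:cuff}. We prove (ii). If the axis of $\gamma$ is a leaf, then $J_{\rho_\sigma}(\gamma)$ is affine in $\sigma$ by \eqref{eq:cuff}.

Otherwise the axis crosses an isolated leaf $\ell$. Orient all the leaves that it meets so that it crosses them from left to right. The element $\rho_\sigma(\gamma)$ is conjugate to $g(\sigma):=\phi(\ell)^{-1}\phi(\gamma\ell)$.

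\begin{claim*}
The map $g$ is admissible.
\end{claim*}

\begin{proof}[Proof of the claim]
The segment of the axis between $\ell$ and $\gamma\ell$ crosses finitely many closed leaves. Near each crossing, it meets all leaves of sufficiently negative index in the two fans. Choose one such leaf of even index on each side, say $\ell'$ before the crossing and $\ell''$ after it, with their fan orientations. This part of the segment contributes the factor
\[
\phi(\bar\ell')^{-1}\phi(\ell'')=R(\ell',\bar\ell')^{-1}R(\ell',\ell'').
\]
The first term lies in $A$ and has affine logarithm. The second is given by \eqref{eq:crossclosed} or by its image under $\dagger$. Both are admissible. The rest of the segment crosses finitely many plaques, and each contributes a factor \eqref{eq:crossplaque}.
\end{proof}

Let $V$ be an irreducible representation of $G$ with highest weight $\chi$. Let $S_k(\sigma)$ be the sum of the entries of $g(\sigma)^k$ in the canonical basis. By the claim, $S_k$ is log-convex and equals the $\ell^1$-norm of this matrix. Gelfand's formula gives
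\[
\chi(J_{\rho_\sigma}(\gamma))=\lim_{k\to\infty}\frac1k\log S_k(\sigma),
\]
so this function is convex. Every dominant form is a non-negative combination of such highest weights.
\end{proof}

\section{Teichm\"uller geometry and minima of length functions}\label{sec:minima}

We now prove Theorem \ref{thm:lengthening}. In \S\ref{sub:minima} and \S\ref{sub:duality} we assume that $\g$ is simply laced, and we abbreviate $J_{\rho_\sigma},L_{\rho_\sigma},D_{\rho_\sigma}$ to $J_\sigma,L_\sigma,D_\sigma$. The general case is treated in \S\ref{sub:folding}.

By density of closed orbits, Theorem \ref{thm:convex}(ii) holds for all currents. The form $\langle\bullet,H\rangle$ is dominant for every $H\in\fa^+$, and for $J\in\fa^+$ we have
\[
\|J\|=\max\{\langle J,H\rangle\mid H\in\fa^+,\ \|H\|=1\}.
\]
Hence $L_\sigma(\mu)$ and $D_\sigma(\mu)$ are convex in $\sigma$. They are smooth by Lemma \ref{lem:analytic}.

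\subsection{Minima are Fuchsian}\label{sub:minima}

\begin{lem}\label{lem:normal}
If $X$ minimizes the length of $\mu\in\cC$ on $\T$, then $L_X(\mu)\le L_\rho(\mu)$ for every Hitchin representation $\rho$.
\end{lem}

\begin{proof}
Let $\zeta$ be a cocycle for $\iota\circ j_X$. The invariant form is non-degenerate on the principal subalgebra $\mathfrak s={\rm Span}\{e,h,f\}$. The orthogonal projection $\zeta'$ of $\zeta$ to $\mathfrak s$ is a cocycle, and it is tangent to $\T$.

In \eqref{eq:variation} we may take $\phi\in\iota(\psl)$, so that $\phi h\in\mathfrak s$. Hence $\dot L_\zeta=\dot L_{\zeta'}$ on closed curves and, by Lemma \ref{lem:analytic}, on currents. By assumption $\dot L_{\zeta'}(\mu)=0$. Thus any parameter $\sigma$ representing $\iota\circ j_X$ is a critical point of the convex function $L_\sigma(\mu)$, and so it is a minimum.
\end{proof}

\begin{pro}\label{pro:minima}
Let $\mu$ be a non-zero current. Then:
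\begin{enumerate}
\item $\inf_{\sigma\in\cP}L_\sigma(\mu)=\inf_{X\in\T}L_X(\mu)$.
\item A Hitchin representation attaining this infimum is Fuchsian.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\nu$ be a filling system of closed curves. Its length is a proper function on $\T$ \cite{Ke83}. For $\epsilon>0$, the length of $\mu+\epsilon\nu$ therefore has a minimum $X_\epsilon\in\T$. By Lemma \ref{lem:normal}, every Hitchin representation $\rho$ satisfies
\begin{equation}\label{eq:epsilon}
L_{X_\epsilon}(\mu)+\epsilon L_{X_\epsilon}(\nu)\le L_\rho(\mu)+\epsilon L_\rho(\nu).
\end{equation}
Letting $\epsilon\to0$, we get $\inf_XL_X(\mu)\le L_\rho(\mu)$. This proves (1).

Suppose now that $\rho$ attains the infimum. Then \eqref{eq:epsilon} gives $L_{X_\epsilon}(\nu)\le L_\rho(\nu)$. So $X_\epsilon$ subconverges, as $\epsilon\to0$, to some $X\in\T$ with $L_X(\mu)=L_\rho(\mu)$. By Lemma \ref{lem:fills}, $\mu$ fills.

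Choose $\sigma_0,\sigma_1\in\cP$ representing $\iota\circ j_X$ and $\rho$. Set $\sigma_t:=(1-t)\sigma_0+t\sigma_1$, and let $I\supset[0,1]$ be the open interval of those $t$ for which $\sigma_t\in\cP$.

\begin{claim*}
For each $\gamma$, the vector $J_{\sigma_t}(\gamma)$ is bounded on $I$.
\end{claim*}

\begin{proof}[Proof of the claim]
The convex function $L_{\sigma_t}(\mu)$ is minimal at $0$ and at $1$, so it is constant on $[0,1]$. Being analytic, it is constant on $I$. Since $\mu$ fills, compactness gives a constant $C_\gamma$ such that $i(\nu',\gamma)\le C_\gamma\, i(\nu',\mu)$ for all currents $\nu'$. By Theorem \ref{thm:liouville}, we get $L_{\sigma_t}(\gamma)\le C_\gamma L_{\sigma_t}(\mu)$. Finally, $\langle\bullet,h\rangle$ is proper on the closed Weyl chamber.
\end{proof}

Suppose that $I$ has a finite endpoint, and let $t$ approach it. By the claim and Theorem \ref{thm:proper}, $\rho_{\sigma_t}$ subconverges up to conjugation to a Hitchin representation. By Theorem \ref{thm:convex}(iii), some non-trivial element has singular Jordan projection in the limit. This contradicts Theorem \ref{thm:hitchin}(1).

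Hence $I=\R$. For every dominant $\chi$, the function $\chi(J_{\sigma_t}(\gamma))$ is convex and bounded on $\R$, so it is constant. We conclude that $J_\rho=\frac12L_Xh$, and $\rho$ is Fuchsian by Lemma \ref{lem:fuchsian}.
\end{proof}

\subsection{Lengthening deformations: Simply laced case}\label{sub:duality}
Let $\rho=\rho_{\sigma_0}$ be non-Fuchsian. By Lemma \ref{lem:analytic}, the set of covectors
\[
K:=\{d_{\sigma_0}L_\bullet(\mu),\ d_{\sigma_0}D_\bullet(\mu)\mid\mu\in\cC,\ |\mu|=1\}
\]
is compact. We claim that its convex hull does not contain $0$.

Otherwise, by homogeneity, there are currents $\mu_0,\dots,\mu_k$ with sum $\mu\neq0$ such that $\sigma_0$ is a critical point of
\[
\Phi(\sigma):=L_\sigma(\mu_0)+D_\sigma(\mu_1)+\dots+D_\sigma(\mu_k).
\]
As $\Phi$ is convex, $\sigma_0$ is a minimum. We have $\Phi(\sigma)\ge L_\sigma(\mu)$, with equality at Fuchsian parameters. Therefore
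\[
L_\rho(\mu)\le\Phi(\sigma_0)\le\inf_{X\in\T}L_X(\mu).
\]
By Proposition \ref{pro:minima}, $\rho$ is Fuchsian, a contradiction.

The convex hull of $K$ is compact, so there is a tangent vector to $\cP$ on which every element of $K$ is at least $1$. Let $\zeta$ be the corresponding cocycle. Taking $\mu=\gamma/|\gamma|$, we obtain the inequalities of Theorem \ref{thm:lengthening}.\qed

\subsection{Lengthening deformations: General case}\label{sub:folding}
The algebras of types $B_n,C_n,F_4,G_2$ are the fixed algebras of diagram automorphisms of $D_{n+1},A_{2n-1},E_6,D_4$. Their Chevalley generators are the sums of the generators over the orbits of the automorphism. Treating each simple factor in this way, we embed $G$ in a simply laced group $\widehat G$.

The two groups have the same principal embedding $\iota$, and $\fa^+$ lies in the open Weyl chamber of $\widehat G$. We scale the form on the factors of $\widehat\g$ so that it extends the form on $\g$.

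A Hitchin representation $\rho$ in $G$ is then Hitchin in $\widehat G$, with the same Jordan projections. By Lemma \ref{lem:fuchsian}, if it is not Fuchsian in $G$, then it is not Fuchsian in $\widehat G$. Let $\widehat\zeta:\Gamma\to\widehat\g$ be the cocycle found in \S\ref{sub:duality}. Its orthogonal projection $\zeta$ to $\g$ is again a cocycle. In \eqref{eq:variation} we may take $\phi\in G$, so $\widehat\zeta(\gamma)$ is only paired with vectors of $\g$. Thus $\dot L_\zeta=\dot L_{\widehat\zeta}$ and $\dot D_\zeta=\dot D_{\widehat\zeta}$. This completes the proof of Theorem \ref{thm:lengthening}.\qed

\section{Entropy and affine actions}\label{sec:applications}

From now on $G$ is arbitrary. We first draw the two consequences of Theorem \ref{thm:lengthening}, and then treat Fuchsian linear parts.

\subsection{Entropy}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $(\rho_t)$ be a real analytic path tangent to the cocycle of Theorem \ref{thm:lengthening}, and let $E\in\{D,L\}$. Apply Lemma \ref{lem:analytic} on the compact set of currents of mass one, where $J_\rho$ does not vanish. We find $C>0$ such that, for all $\gamma\ne1$ and all small $|t|$,
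\[
C^{-1}|\gamma|\le E_\rho(\gamma)\le C|\gamma|,\qquad
\big|E_{\rho_t}(\gamma)-E_\rho(\gamma)-t\dot E_\zeta(\gamma)\big|\le Ct^2|\gamma|.
\]
In particular $0<\delta_E(\rho)<\infty$. With $c':=1/(2C)$ and $t>0$ small, we obtain
\[
E_{\rho_t}\ge(1+c't)E_\rho,\qquad E_{\rho_{-t}}\le(1-c't)E_\rho.
\]
Hence $\delta_E(\rho_t)\le\delta_E(\rho)/(1+c't)$ and $\delta_E(\rho_{-t})\ge\delta_E(\rho)/(1-c't)$, which gives the statement.
\end{proof}

\subsection{Non-Fuchsian linear part}
The next statement is the elementary direction of the properness criterion of \cite{GLM09}, adapted to our setting. Together with Theorem \ref{thm:lengthening}, it proves the existence part of Theorem \ref{thm:affine}.

\begin{pro}
Let $\rho$ be Hitchin. If $\dot L_\zeta(\gamma)\ge|\gamma|$ for all $\gamma\neq1$, then the action \eqref{eq:affine} is properly discontinuous.
\end{pro}

\begin{proof}
For distinct $p,q\in\partial\Gamma$, set $H(p,q):=2\phi h/\|h\|^2$, where $\phi$ is a frame for $(\xi(p),\xi(q))$. Since $MA$ fixes $h$, the map $H$ is well defined and continuous. As $\rho(\gamma)$ fixes $H(\gamma^+,\gamma^-)$, formula \eqref{eq:variation} gives
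\begin{equation}\label{eq:margulis}
\dot L_\zeta(\gamma)=\langle\gamma\cdot y-y,\,H(\gamma^+,\gamma^-)\rangle\qquad\text{for every }y\in\g.
\end{equation}

Suppose that there are distinct $\gamma_n\in\Gamma$ and points $y_n\in\g$ such that $y_n$ and $\gamma_n\cdot y_n$ are bounded. Up to extraction, $\gamma_n\to p$ and $\gamma_n^{-1}\to q$ for some $p,q\in\partial\Gamma$. After multiplying all $\gamma_n$ on the left by a fixed element, we may assume that $p\neq q$. Then $(\gamma_n^+,\gamma_n^-)\to(p,q)$. The axes of the $\gamma_n$ meet a fixed compact set, so $|\gamma_n|\to\infty$. But $\dot L_\zeta(\gamma_n)$ is bounded by \eqref{eq:margulis}, a contradiction.
\end{proof}

\subsection{Fuchsian linear part}
The following completes the proof of Theorem \ref{thm:affine}.

\begin{pro}
If $\rho$ is Fuchsian, then the action \eqref{eq:affine} is not properly discontinuous for any cocycle $\zeta$.
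\end{pro}

\begin{proof}
Up to an automorphism of $\g$, we have $\rho=\iota\circ j_X$. We regard $\Gamma$ as a lattice in $S:=\psl$. The geodesic flow on $\Gamma\backslash S$ is right multiplication by the diagonal group $(d_t)$, where $\iota(d_t)=\exp(th/2)$.

Using a partition of unity, choose a smooth map $\psi:S\to\g$ with $\psi(\gamma g)=\gamma\cdot\psi(g)$. The function
\[
Y(g):=\iota(g)^{-1}\frac{d}{dt}\Big|_{t=0}\psi(gd_t)
\]
descends to $\Gamma\backslash S$. Write $Y=Y_-+Y_0+Y_+$ according to $\g=\fn^-\oplus\fa\oplus\fn^+$.

\smallskip
\noindent\textbf{Step 1.} \emph{The function $Y_0$ has mean zero for the Haar measure.}

By invariance of the measure, the map
\[
\beta(k):=\int_{\Gamma\backslash S}\iota(g)^{-1}\big(\psi(gk)-\psi(g)\big)\,dg
\]
is a continuous cocycle of $S$ with values in $\g$. Since $S$ is semisimple, $\beta(k)=\iota(k)y-y$ for some $y\in\g$. So the $\fa$-component of $\beta(d_t)$ vanishes. This component equals $t\int Y_0\,dg$.

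\smallskip
\noindent\textbf{Step 2.} \emph{There are $g_n\in S$ and $T_n\to\infty$ such that $\int_0^{T_n}Y_0(g_nd_t)\,dt$ is bounded.}

Let $Q\subset\fa$ be the set of periods of $Y_0$ over closed orbits. Suppose that $0$ is not in the convex hull of $Q$. Then some linear form $\omega$ is non-negative on $Q$ and does not vanish identically on it. By the positive Liv\v{s}ic theorem \cite{LT05}, $\omega(Y_0)$ is cohomologous to a continuous non-negative function. By Step 1 this function is zero. So $\omega$ vanishes on $Q$, a contradiction.

Thus $\sum_{j=1}^kc_jq_j=0$ for some periods $q_j\in Q$ and some $c_j>0$. By the specification property \cite{KH95}, for each $n$ there is an orbit segment that shadows the $j$-th closed orbit $\lfloor nc_j\rfloor$ times, for $j=1,\dots,k$ in turn, with bounded transition times. The shadowing is exponential and $Y_0$ is smooth. Hence the integral over this segment is within bounded distance of $\sum\lfloor nc_j\rfloor q_j$, which is bounded.

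\smallskip
\noindent\textbf{Step 3.} \emph{The action is not proper.}

Following \cite{GLM09}, we correct $\psi$ by setting
\[
\widehat\psi(g):=\psi(g)+\int_0^\infty\iota(gd_t)Y_-(gd_t)\,dt-\int_{-\infty}^0\iota(gd_t)Y_+(gd_t)\,dt.
\]
The integrals converge because $\iota(d_t)$ contracts $\fn^-$ for $t>0$ and $\fn^+$ for $t<0$. The map $\widehat\psi$ is continuous and equivariant, and it satisfies
\[
\widehat\psi(gd_T)=\widehat\psi(g)+\iota(g)\int_0^TY_0(gd_t)\,dt.
\]
Take the $g_n$ of Step 2 in a compact fundamental domain, and write $g_nd_{T_n}=\gamma_ng_n'$ with $g_n'$ in the same domain. Then $\gamma_n$ leaves every finite subset of $\Gamma$. On the other hand, both $\widehat\psi(g_n')$ and $\gamma_n\cdot\widehat\psi(g_n')=\widehat\psi(g_nd_{T_n})$ are bounded.
\end{proof}

\end{document}
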